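# Broer's vanishing problem for orthogonal and symplectic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a complex group of type $B$, $C$ or $D$, and let $\mathfrak a$ be any $B$-stable subspace of the nilradical of a Borel subalgebra. We prove that every dominant line bundle on $G\times^B\mathfrak a$ has vanishing higher cohomology. This settles, in these types, Broer's problem on dominant vector bundles over $T^*(G/P)$ and the analogue of the Chen–Haiman conjecture. In particular, the parabolic Lusztig $q$-analogues of these types have nonnegative coefficients for all dominant weights.

## 1. Introduction

Let $G$ be a simply connected semisimple group over $\mathbb C$, let $B$ be a Borel subgroup, and let $\mathfrak n$ be the nilradical of its Lie algebra. For a $B$-stable subspace $\mathfrak a\subset\mathfrak n$, put $X_{\mathfrak a}=G\times^B\mathfrak a$. Write $\mathcal L_\mu$ for the line bundle $G\times^B\mathbb C_{-\mu}$ and for its pullbacks. The question is whether

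$$H^i(X_{\mathfrak a},\mathcal L_\mu)=0\qquad(i>0)\tag{V}$$

for every dominant weight $\mu$.

Suppose $\mathfrak a=\mathfrak n_P$ is the nilradical for a parabolic subgroup $P$ with Levi factor $L$. Then (V) concerns the vector bundle on $T^*(G/P)$ attached to the dual of the irreducible $L$-module $V_L(\mu)$. This case is Broer's problem [Br2, 3.16]. In type $A$ it was conjectured by Shimozono and Weyman [SW], and extended to all $\mathfrak a$ by Chen and Haiman [Ch].

### Previous results

- Broer proved (V) for $\mathfrak a=\mathfrak n$ [Br1]. He also proved it for $\mathfrak a=\mathfrak n_P$ when $\mu$ is a character of $P$, and when $P$ is the minimal parabolic of a short root [Br2].
- Hague [Ha] proved further parabolic cases, including the case where $\mu+2\rho_L$ is dominant. Panyushev [Pa] gave a sufficient condition for general $\mathfrak a$, based on Grauert–Riemenschneider vanishing.
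- In type $A$, Blasiak, Morse and Pun [BMP] proved the positivity that (V) predicts, and Kato [Ka] proved (V) for all $\mathfrak a$. Grantcharov [Gr] recently simplified the parabolic case in type $A$.
- For $\mu=0$, Fenn and Sommers [FS, §5.1] proved (V) for all $\mathfrak a$ in type $A$ and stated the expectation that it holds in all types. As they recall, it is known in all types for Jacobson–Morozov ideals.

To my knowledge, both the parabolic and the general question were open in types $B$, $C$ and $D$.

### New results

**Theorem.** *Let $G$ be of type $B$, $C$ or $D$. Then (V) holds for every $B$-stable subspace $\mathfrak a\subset\mathfrak n$ and every dominant weight $\mu$.*

Singular weights and spin weights are included. With Kato's theorem, this covers all classical groups. The exceptional types are not treated here.

Let $\Psi$ be the set of roots of $\mathfrak a$. Define the generalized Kostka–Foulkes polynomial

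$$m^\Psi_{\lambda\mu}(q)=\sum_{w\in W}(-1)^{\ell(w)}\,\big[e^{w(\lambda+\rho)-\mu-\rho}\big]\prod_{\alpha\in\Psi}\frac1{1-qe^\alpha}.$$

For $\mathfrak a=\mathfrak n_P$ this is the parabolic Lusztig $q$-analogue.

**Corollary.** *Let $G$ be of type $B$, $C$ or $D$, and let $\lambda,\mu,\nu$ be dominant.*

1. *For every parabolic $P$, the bundle on $T^*(G/P)$ attached to $V_L(\mu)^*$ has no higher cohomology.*
2. *The polynomials $m^\Psi_{\lambda\mu}(q)$ and $m^\Psi_{\lambda+\nu,\mu+\nu}(q)-m^\Psi_{\lambda\mu}(q)$ have nonnegative coefficients.*
3. *Let $e$ be an even nilpotent belonging to an $\mathfrak{sl}_2$-triple with dominant semisimple element. Let $P$ be its parabolic and $\Psi$ the set of roots of $\mathfrak n_P$. Filter the space of $L$-highest weight vectors of weight $\mu$ in $V(\lambda)$ by $F_j=\ker e^{j+1}$. Then $\sum_j\dim(F_j/F_{j-1})q^j=m^\Psi_{\lambda\mu}(q)$.*

*Proof from the Theorem.* Part 1 follows from Borel–Weil on the fibres of $G/B\to G/P$.

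By Bott's theorem, $m^\Psi_{\lambda\mu}(q)$ is the graded multiplicity of $V(\lambda)^*$ in the Euler characteristic of $\mathcal L_\mu$ on $X_{\mathfrak a}$. By (V) it is therefore the graded multiplicity in $H^0$. Multiplication by a highest weight vector of $H^0(G/B,\mathcal L_\nu)$ is injective, preserves degrees, and sends highest weight vectors to highest weight vectors. This gives part 2.

Hague [Ha, §3.2] proved part 3 under the hypothesis that part 1 holds. ∎

### Method

The strategy loosely resembles the *separation* algorithm of Jang and Kwon [JK]. They cut a type $D$ tableau along the Levi subalgebra of type $A$. They then slide its "tails" one column at a time, using only type $A$ moves, until the tails separate from a "body" that models polynomials on a space of bilinear forms.

Our argument is geometric.

1. We keep only the part of a self-orthogonal flag up to and around its middle. This gives a Bott–Samelson variety of affine type $A$, carrying a vector bundle of bilinear forms (§§3, 6). Lattice models of this kind are used in type $A$ in [Lu, Ka, Gr].
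2. The total space fails to be log Calabi–Yau by a single column of zeros and ones, which we call the tail (§3).
3. We slide the tail off, one simple reflection at a time. This separates the structure sheaf into logarithmic canonical sheaves (§4).
4. A dimension estimate and Saito's vanishing theorem show that each piece is acyclic (§5).

The terms "tail" and "separation" are taken from [JK]; none of its theorems is needed.

## 2. Two vanishing lemmas

Varieties are complex and not necessarily irreducible. A constructible complex lies in ${}^pD^{\le0}$ if its $i$-th cohomology sheaf has support of dimension at most $-i$, for all $i$. We use two facts from [BBD, 4.1.1, 4.2.4].

- If $g$ is affine, then $Rg_*$ preserves ${}^pD^{\le0}$ (Artin vanishing).
- If the fibres of $g$ have dimension at most $e$, then $g^*[e]$ preserves ${}^pD^{\le0}$.

We also use the following results of Saito on mixed Hodge modules.

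- **(S1)** The exact functors $\operatorname{gr}^F_k\operatorname{DR}$ on derived categories commute with projective direct images [Sa1, 2.3.7], [Sa2].
- **(S2)** If $j$ is the inclusion of the complement of a normal crossing divisor $E$ in a smooth $d$-fold, then $\operatorname{gr}^F_{-k}\operatorname{DR}(j_*\mathbb Q^H[d])\simeq\Omega^k(\log E)[d-k]$ [Sa2, 3.11].
- **(S3)** If $\mathcal M$ is a mixed Hodge module on a projective variety and $\mathcal A$ is ample, then $H^i(\operatorname{gr}^F_k\operatorname{DR}(\mathcal M)\otimes\mathcal A)=0$ for $i>0$ [Sa2, §2.g].

Let $S$ be smooth of pure dimension $d$. Let $D=\sum D_p$ be a simple normal crossing divisor, and put $U=S\setminus D$. Divide the $D_p$ into two groups, so that $D=D_*+D_!$. Let $j_p:S\setminus D_p\to S$ be the inclusion, and put

$$\mathcal K_p=\begin{cases}Rj_{p*}\mathbb Q&\text{if }D_p\subset D_*,\\ j_{p!}\mathbb Q&\text{if }D_p\subset D_!,\end{cases}\qquad \mathcal G=\Big(\bigotimes_p\mathcal K_p\Big)[d].$$

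Equivalently, $\mathcal G$ is the direct image of $\mathbb Q_U[d]$ on $S\setminus D_!$, extended by zero to $S$.

**Lemma 2.1.** *Let $Q$ be smooth and projective with an ample line bundle $\mathcal A$, and let $\mathcal P$ be quasi-projective. Let $f=(f_1,f_2):S\to Q\times\mathcal P$ be projective. If $Rf_*\mathcal G\in{}^pD^{\le0}$, then*

$$R^if_{2*}\big(\omega_S(D_*)\otimes f_1^*\mathcal A\big)=0\qquad(i>0).$$

*Proof.* Regard $\mathcal G$ as a complex of mixed Hodge modules, and write $\operatorname{gr}=\operatorname{gr}^F_{-d}\operatorname{DR}$. Let $j:S\setminus D_*\to S$ be the inclusion.

The cone of $\mathcal G\to j_*\mathbb Q^H[d]$ is the restriction of $j_*\mathbb Q^H[d]$ to $D_!$. By Mayer–Vietoris and transversality, it is an iterated extension of shifts of the analogous direct images on intersections of components of $D_!$. These intersections have dimension less than $d$, so (S1) and (S2) show that $\operatorname{gr}$ kills the cone. Hence

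$$\operatorname{gr}\mathcal G=\omega_S(D_*),\qquad \operatorname{gr}(f_*\mathcal G)=Rf_*\omega_S(D_*).$$

After composing with a closed embedding, we may assume that $\mathcal P$ is open in a projective space $\mathbb P$. By hypothesis, $f_*\mathcal G$ is an iterated extension of objects $\mathcal M[k]$, with $k\ge0$ and $\mathcal M$ a mixed Hodge module.

Extend each $\mathcal M$ to $Q\times\mathbb P$ and apply (S3) to $\mathcal A\boxtimes\mathcal O(m)$. For $m\gg0$, Serre's theorems give $R^i\mathrm{pr}_{2*}(\operatorname{gr}\mathcal M\otimes\mathcal A)=0$ for $i>0$. The lemma follows. ∎

The next lemma is a form of Artin vanishing, in the spirit of [EV].

**Lemma 2.2.** *Let $f:S\to Y$ be projective. Let $A=\sum a_pD_p$ be a divisor with $a_p>0$ on $D_*$ and $a_p\le0$ on $D_!$. Suppose that $\mathcal O(A)\cong\varphi^*\mathcal O(1)$ for a morphism $\varphi:S\to\mathbb P^e$, and that*

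$$\dim\,U\times_{Y\times\mathbb P^e}U\le d.$$

*Then $Rf_*\mathcal G\in{}^pD^{\le0}$.*

*Proof.* Let $\pi:E\to S$ be the total space of $\mathcal O(-A)$. Its rational section $1$ gives a locally closed embedding $\iota:U\to E$. Over a coordinate polydisc, $\iota(z)=(z,\prod z_p^{-a_p})$.

We claim that $R\pi_*\iota_!\mathbb Q[d]\cong\mathcal G$. Over $S\setminus D_!$ the embedding $\iota$ is closed, so the claim holds there.

Now take a polydisc centred on a component $D_p\subset D_!$. Over it, the cohomology of $\iota_!\mathbb Q$ is that of the pair $(\overline{\iota U},\overline{\iota U}\setminus\iota U)$. Multiply $z_p$ by $s$ and the fibre coordinate by $s^{-a_p}$, for $0\le s\le1$. This deforms the pair into its second member. So the stalks along $D_!$ vanish, which proves the claim.

The map $\varphi$ embeds $E$ as a closed subset of $S\times\mathbb A^{e+1}$. Hence the induced map $g:E\to Y\times\mathbb A^{e+1}$ is proper. The fibres of $g\iota$ lie in fibres of $(f,\varphi)|_U$. So the locus over which they have dimension at least $k$ has dimension at most $d-2k$. This gives $R(g\iota)_!\mathbb Q[d]\in{}^pD^{\le0}$.

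By the claim, $Rf_*\mathcal G$ is the direct image of this complex under the affine projection to $Y$. Artin vanishing finishes the proof. ∎

## 3. Lattices, forms and the tail

From now on, $V$ is an $N$-dimensional space with a nondegenerate form satisfying $(v,v')=\varepsilon(v',v)$, where $\varepsilon=\pm1$. The Lie algebra of $G$ is $\mathfrak g=\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$. Put

$$n=\lfloor N/2\rfloor,\qquad M=N+2,\qquad O=\mathbb C[[t]].$$

### 3.1 Bott–Samelson varieties

The *index* of an $O$-lattice in $\mathbb C((t))^M$ is its virtual codimension in $O^M$. A *periodic flag* is a sequence $(\Lambda_i)_{i\in\mathbb Z}$ of lattices such that $\Lambda_i$ has index $i$, $\Lambda_{i+1}\subset\Lambda_i$, and $\Lambda_{i+M}=t\Lambda_i$.

An *adapted basis* is a family $e_j\in\Lambda_{j-1}\setminus\Lambda_j$ with $e_{j+M}=te_j$. The standard basis defines the standard flag, which has $\Lambda_0=O^M$. Let $s_i$ be the $M$-periodic permutation of $\mathbb Z$ that exchanges $i$ and $i+1$.

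For a word $\mathbf i=(i_1,\dots,i_r)$ in $\mathbb Z/M$, not necessarily reduced, let $Z_{\mathbf i}$ be the variety of galleries $(\Lambda^0,\dots,\Lambda^r)$. Here $\Lambda^0$ is the standard flag, and $\Lambda^p$ agrees with $\Lambda^{p-1}$ outside the positions congruent to $i_p$.

This variety is a tower of $\mathbb P^1$-bundles. The divisors $D_p=\{\Lambda^p=\Lambda^{p-1}\}$ have simple normal crossings. Their intersections are the varieties $Z_{\mathbf j}$ for subwords $\mathbf j$.

We write Picard groups additively. Let $\varpi_i^p$ be the class of $\det(t^{-c}O^M/\Lambda_i^p)$ for $c\gg0$. It is nef and $M$-periodic in $i$. Put

$$y_i^p=\varpi_i^p-\varpi_{i-1}^p=[\Lambda^p_{i-1}/\Lambda^p_i],\qquad \theta^p=\sum_{i\in\mathbb Z/M}\varpi_i^p.$$

Then $\sum_{i\in\mathbb Z/M}y_i^p=0$, and all these classes vanish for $p=0$.

For $i=i_p$, the divisor $D_p$ is the zero locus of the map $\Lambda_i^{p-1}/\Lambda_{i+1}^{p-1}\to\Lambda_{i-1}^p/\Lambda_i^p$. Therefore

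$$y_i^p=y_{i+1}^{p-1}+D_p,\qquad y_{i+1}^p=y_i^{p-1}-D_p,\qquad \theta^p-\theta^{p-1}=D_p+y_{i+1}^{p-1}-y_i^{p-1}.\tag{1}$$

The other $y_j$ are unchanged at step $p$. The relative tangent bundle of step $p$ has class $y_i^p-y_{i+1}^p=D_p+\theta^p-\theta^{p-1}$. Summing over $p$ gives

$$-K_{Z_{\mathbf i}}=\sum_pD_p+\theta^r.\tag{2}$$

### 3.2 Forms

A *form* is a pairing

$$\beta(v,v')=\operatorname{Res}_{t=0}\,v(-t)^Th(t)v'(t),\qquad h\in\operatorname{Mat}_M\mathbb C((t)),\quad h(-t)^T=-\varepsilon h(t).$$

It satisfies $\beta(v,v')=\varepsilon\beta(v',v)$ and $\beta(tv,v')=-\beta(v,tv')$. If $\det h\ne0$, the annihilator $\Gamma^\vee$ of a lattice $\Gamma$ of index $i$ is a lattice of index $-\operatorname{val}\det h-i$.

Call $\beta$ *admissible* if the coefficient of $t^{-N}$ in $\det h$ is nonzero. For a periodic flag $\Lambda$, put

$$\mathfrak s(\Lambda)=\{\beta:\ \beta(\Lambda_i,\Lambda_{N-i})=0\text{ for all }i\}.$$

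Comparing indices shows that $\beta\in\mathfrak s(\Lambda)$ is admissible exactly when $\Lambda_i^\vee=\Lambda_{N-i}$ for all $i$.

In an adapted basis, the value $\beta(e_j,e_l)$ depends, up to sign, only on the class of $(j,l)$ under

$$(j,l)\sim(l,j)\sim(j+M,l-M).$$

It is forced to vanish exactly when $l=j+sM$ with $\varepsilon(-1)^s=-1$. We call all other classes *coordinates*. They are independent, subject only to vanishing for $j+l\gg0$.

The space $\mathfrak s(\Lambda)$ is cut out by the coordinates with $j+l>N+1$. On an admissible element of $\mathfrak s(\Lambda)$, every $\beta(e_j,e_{N+1-j})$ is nonzero.

Only finitely many words will occur in the proof. Fix $C\ge N$ so large that, for all flags in galleries of these types, $\mathfrak s(\Lambda)$ contains every $h$ divisible by $t^{C+1}$ and has poles of order at most $C$. Let $\mathcal H$ be the set of admissible forms $h=\sum_{|l|\le C}h_lt^l$. It is open in a finite-dimensional vector space. Define

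$$S_{\mathbf i}=\{(\Lambda^\bullet,\beta)\in Z_{\mathbf i}\times\mathcal H:\ \beta\in\mathfrak s(\Lambda^r)\}.$$

This variety is projective over $\mathcal H$. It is also open in the vector bundle $\mathfrak s$ on $Z_{\mathbf i}$ whose fibres are the truncated spaces $\mathfrak s(\Lambda^r)$, so it is smooth. We keep the names $D_p$ and $y_i^p$ for the pullbacks to $S_{\mathbf i}$.

### 3.3 The tail

Call the numbers $\xi_s=(N+1+sM)/2$, for $s\in\mathbb Z$, *mirrors*. A mirror is *orthogonal* if $\varepsilon(-1)^s=1$ and *symplectic* otherwise. The two kinds alternate. A mirror that is an integer occurs only for odd $N$, and it is then orthogonal.

The *tail* is the following $M$-periodic vector $\gamma$:

$$\gamma_j=\begin{cases}1&\text{if $j$ lies strictly between an orthogonal mirror and the next mirror,}\\0&\text{otherwise.}\end{cases}$$

For any periodic vector $\delta$, put $y^p_\delta=\sum_{j\in\mathbb Z/M}\delta_jy_j^p$.

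**Lemma 3.1.** $K_{S_{\mathbf i}}+\sum_pD_p+y^r_\gamma=0$.

*Proof.* By (2), it suffices to prove that

$$\det\mathfrak s=-\theta^r+y^r_\gamma=\sum_{i\in\mathbb Z/M}(-1+\gamma_i-\gamma_{i+1})\varpi_i^r.$$

A line bundle on $Z_{\mathbf i}$ is determined by its degrees on the curves $\bigcap_{p'\ne p}D_{p'}$. On such a curve, $\Lambda^r$ runs through the flags that differ from the standard one only at $i=i_p$. There $\varpi_i^r$ has degree $1$, and the other $\varpi_j^r$ have degree $0$.

Compare the weights of the diagonal torus at the two fixed points of the curve. This gives

$$\deg\mathfrak s=-\sum\big(s_i(j)+s_i(l)-j-l\big),$$

where the sum is over coordinates with $j+l\le N+1<s_i(j)+s_i(l)$. Up to equivalence there are only two candidates:

- $(i,N+1-i)$, when $i+\frac12$ is not a mirror;
- $(i,N-i)$, when $i+\frac12$ is a mirror.

The first contributes $-2$ if $i$ is a mirror, and $-1$ otherwise. The second contributes $-2$ if the mirror is orthogonal, and is not a coordinate if the mirror is symplectic.

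So the degree is $0$ if $i+\frac12$ is a symplectic mirror, $-2$ if $i$ or $i+\frac12$ is an orthogonal mirror, and $-1$ otherwise. In each case it equals $-1+\gamma_i-\gamma_{i+1}$. ∎

## 4. Sliding the tail

Slide $\gamma$ from the end of the word to its beginning by setting $\gamma^r=\gamma$ and $\gamma^{p-1}=s_{i_p}\gamma^p$. Define the *sign* of the $p$-th letter by

$$\eta_p=\gamma^p_{i_p}-\gamma^p_{i_p+1}\in\{-1,0,1\}.$$

It depends only on that letter and on the letters after it. On $S_{\mathbf i}$ put

$$D_*=\sum_{\eta_p\ge0}D_p,\qquad D_!=\sum_{\eta_p=-1}D_p,$$

and let $\mathcal G_{\mathbf i}$ be the complex defined in §2.

By (1), $y^p_{\gamma^p}=y^{p-1}_{\gamma^{p-1}}+\eta_pD_p$. Hence

$$y^r_\gamma=\sum_p\eta_pD_p.\tag{3}$$

**Proposition 4.1 (separation).** *The sheaf $\mathcal O_{S_{\mathbf i}}$ has a finite filtration whose quotients are sheaves $\omega_{S_{\mathbf j}}(D_*)$ for subwords $\mathbf j$ of $\mathbf i$. Here $D_*$ is formed using the signs of $\mathbf j$.*

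*Proof.* Put

$$\mathcal F_p(\mathbf i)=\mathcal O_{S_{\mathbf i}}\Big(-\sum_{p'>p,\ \eta_{p'}=1}D_{p'}\Big).$$

We show by induction on $p$, for all words at once, that $\mathcal F_p(\mathbf i)$ has such a filtration. Lemma 3.1 and (3) give $\mathcal F_0(\mathbf i)\cong\omega_{S_{\mathbf i}}(D_*)$.

If $\eta_p\ne1$, then $\mathcal F_p(\mathbf i)=\mathcal F_{p-1}(\mathbf i)$. If $\eta_p=1$, let $\mathbf i'$ be $\mathbf i$ with its $p$-th letter deleted. The later letters keep their signs, so restriction to $D_p=S_{\mathbf i'}$ gives an exact sequence

$$0\to\mathcal F_{p-1}(\mathbf i)\to\mathcal F_p(\mathbf i)\to\mathcal F_{p-1}(\mathbf i')\to0.$$

This completes the induction. Finally, $\mathcal F_r(\mathbf i)=\mathcal O_{S_{\mathbf i}}$. ∎

## 5. The perverse estimate

In type $D$, the form $\beta$ makes $\Lambda^r_{n-1}/\Lambda^r_{n+1}$ a hyperbolic plane. One of its two isotropic lines comes from $\Lambda_n^r$. We call the lattice given by the other line the *twin* of the last flag.

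A *recording map* is a morphism $f:S_{\mathbf i}\to Y\times\mathcal H$, with $Y$ a product of Grassmannians, that records:

- the form $\beta$;
- a chosen finite set of the lattices $\Lambda_i^p$;
- optionally, in type $D$, the twin of the last flag.

Recording maps are projective.

**Proposition 5.1.** *For every word $\mathbf i$ and every recording map $f$, we have $Rf_*\mathcal G_{\mathbf i}\in{}^pD^{\le0}$.*

We first lengthen the word without changing the direct image. We then verify the hypotheses of Lemma 2.2.

### Step 1. Lengthening the word

Choose an ample divisor $A_0=\sum_{p\le r}b_pD_p$ on $Z_{\mathbf i}$ with all $b_p>0$. It exists by induction along the tower of $\mathbb P^1$-bundles. After scaling, $A_0-\theta^r$ is nef. Choose a positive integer $R$ with $RM>b_p$ for all $p$.

View the entries of $\gamma$ as particles on $\mathbb Z$, and let $\kappa$ be the number of ones in a period. Using periodic adjacent exchanges $01\to10$, move every one to the left past exactly $R(M-\kappa)$ zeros. Let $\mathbf v$ be the word of these exchanges, and let $\bar{\mathbf v}$ be its reverse. No two particles cross twice, so both words are reduced.

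Put $\mathbf w=\mathbf i\,\mathbf v\,\bar{\mathbf v}$. In this word, the letters of $\bar{\mathbf v}$ have sign $-1$, those of $\mathbf v$ have sign $+1$, and those of $\mathbf i$ keep their signs.

For any word beginning with $\mathbf i$, define $f$ by recording $\beta$ and the same lattices from the $\mathbf i$-part. If the twin is recorded, use the twin of the new last flag. We claim that

$$Rf_*\mathcal G_{\mathbf w}\cong Rf_*\mathcal G_{\mathbf i}.\tag{4}$$

This is the familiar cancellation of a standard and a costandard object in the Hecke category. Here are the details.

Consider the two equal letters where $\mathbf v$ meets $\bar{\mathbf v}$, in positions $p$ and $p+1$. Forgetting $\Lambda^p$ is a $\mathbb P^1$-bundle $\varrho$, and $f$ factors through $\varrho$. The sections $D_p$ and $D_{p+1}$ coincide exactly over the divisor $E=\{\Lambda^{p-1}=\Lambda^{p+1}\}$. This divisor is the variety attached to the word with both letters deleted.

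On a fibre outside $E$, the cohomology of $\mathcal K_p\otimes\mathcal K_{p+1}$ is $H^*(\mathbb A^1,\mathrm{pt})=0$. Over $E$, this complex is the extension by zero of the constant sheaf on an $\mathbb A^1$-bundle. Hence

$$R\varrho_*(\mathcal K_p\otimes\mathcal K_{p+1})=\mathbb Q_E[-2].$$

The other factors $\mathcal K_{p'}$ are pulled back along $\varrho$, and their divisors are transverse to $E$. Their signs are unchanged by deleting the two letters. So the projection formula cancels the two letters. Repeating this proves (4).

### Step 2. A divisor with the required signs

Let $r'$ be the length of $\mathbf{iv}$. Along $\mathbf v$, attach to each particle the class $y^p_j$ of its current position $j$. By (1), an exchange at step $p$ adds $D_p$ to the class of the one and subtracts $D_p$ from the class of the zero.

Modulo $M$, each pair consisting of a one and a zero is exchanged exactly $R$ times. Summing the last formula of (1) over $\mathbf v$ therefore gives

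$$\theta^{r'}-\theta^r=R\big((M-\kappa)y^r_\gamma-\kappa\,y^r_{1-\gamma}\big)+\sum_{r<p\le r'}c_pD_p=RM\,y^r_\gamma+\sum_{r<p\le r'}c_pD_p,$$

with all $c_p>0$. By (3), the nef class $(A_0-\theta^r)+\theta^{r'}$ on $Z_{\mathbf{iv}}$ is represented by

$$\sum_{p\le r}(b_p+RM\eta_p)D_p+\sum_{r<p\le r'}c_pD_p.$$

Its coefficients are positive where $\eta_p\ge0$ and negative where $\eta_p=-1$.

Take a large multiple, add an ample divisor supported on $\bigcup D_p$, and scale again. This gives a very ample divisor on $Z_{\mathbf{iv}}$ with the same signs. Let $A$ be its pullback to $S_{\mathbf w}$. The coefficients of $A$ on the letters of $\bar{\mathbf v}$ are zero, so $A$ has the signs required in Lemma 2.2.

### Step 3. The dimension estimate

Let $U=S_{\mathbf w}\setminus\bigcup D_p$. It remains to prove that

$$\dim\,U\times_{Z_{\mathbf{iv}}\times\mathcal H}U\le\dim U.\tag{5}$$

Fix a gallery in $Z_{\mathbf w}\setminus\bigcup D_p$. Let $\Lambda$ be its last flag, and let $\Lambda'$ be the last flag of its $\mathbf{iv}$-part.

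Consider all galleries outside $\bigcup D_p$ with the same $\mathbf{iv}$-part. Since $\bar{\mathbf v}$ is reduced, they are determined by their last flags $\tilde\Lambda$. These flags form a Schubert cell $\mathcal C$ relative to $\Lambda'$. So it suffices to show that

$$\dim\{(\tilde\Lambda,\beta)\in\mathcal C\times\mathcal H:\ \beta\in\mathfrak s(\Lambda)\cap\mathfrak s(\tilde\Lambda)\}\le\operatorname{rank}\mathfrak s.\tag{6}$$

Choose a basis adapted to $\Lambda$ such that $\Lambda'$ is obtained by permuting the basis vectors as $\mathbf v$ permutes the particles. For $c=0,1$, let $W_c$ be the $\mathbb C((t))$-span of the $e_j$ with $\gamma_j=c$.

The cell $\mathcal C$ is swept out from $\Lambda$ by the root subgroups $e_j\mapsto e_j+ze_i$, where $i<j$ are particles that cross. For such a pair, $\gamma_i=0$ and $\gamma_j=1$. Hence every flag in $\mathcal C$ has the form

$$\tilde\Lambda=(1+\zeta)\Lambda,\qquad\zeta\in\operatorname{Hom}_{\mathbb C((t))}(W_1,W_0).$$

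This flag determines $\zeta$ exactly modulo maps that preserve $\Lambda$. Let $I$ be the stabilizer of $\Lambda$ in $GL(W_0)\times GL(W_1)$. We treat each $I$-orbit of such flags separately.

**Normal form.** Write $E_{ij}$ for the $\mathbb C((t))$-linear map that sends $e_j$ to $e_i$ and kills the basis vectors in the other residue classes.

Choose a nonzero entry $e_j\mapsto e_i$ of $\zeta$ with $j-i$ maximal. Replace $e_i$ by $\zeta e_j$. Then subtract multiples of $e_j$ from the other basis vectors of $W_1$ to clear their $\mathbb C((t))e_i$-components. By maximality of $j-i$, the new basis is still adapted. Continue with the remaining residue classes, and at the end discard the terms that preserve $\Lambda$.

Thus each orbit has a representative $\zeta=\sum E_{ij}$ in which each pair satisfies $i<j$, $\gamma_i=0$ and $\gamma_j=1$, and all endpoints are distinct modulo $M$. Call these pairs and their translates *arcs*.

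Let $u$ be the periodic involution of $\mathbb Z$ that exchanges the two ends of each arc. Replace $e_i$ by $e_i+e_j$ for each arc $(i,j)$. The resulting basis $(e_l)$ is adapted to $\Lambda$, and $(e_{u(l)})$ is adapted to $\tilde\Lambda$. So $u$ is the relative position of the two flags. Since $u$ determines the orbit, only finitely many orbits meet $\mathcal C$.

**Dimension of the orbit.** All counts below are modulo translation by $M$. Let

- $\mathsf a$ be the number of arcs;
- $\mathsf p$ be the number of pairs consisting of an arc and an integer strictly inside it;
- $\mathsf c$ be the number of crossing pairs of arcs.

The tangent space to the orbit is spanned by the following maps, as $(i,j)$ runs over the arcs:

$$E_{i'j}\quad(i\le i'<j,\ \gamma_{i'}=0),\qquad E_{ij'}\quad(i<j'\le j,\ \gamma_{j'}=1).$$

An arc contributes one map for itself and one for each interior point. Two different arcs contribute a common map exactly when they cross, and then just one. So the orbit has dimension $\mathsf a+\mathsf p-\mathsf c$.

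Let $\ell$ be the number of inversions of $u$. Each arc gives one inversion. An arc together with a fixed point inside it gives two more, a nested pair of arcs gives four more, and a crossing pair gives two more. Hence $\ell=\mathsf a+2\mathsf p-2\mathsf c$, and

$$\dim(\text{orbit})=\frac{\ell+\mathsf a}2.\tag{7}$$

**Codimension of the forms.** We may assume that $\mathfrak s(\Lambda)\cap\mathfrak s(\tilde\Lambda)$ contains an admissible form $\beta$, since otherwise the orbit contributes nothing to (6).

Put $\sigma(j)=N+1-j$. Since $\beta(e_j,e_{\sigma j})\ne0$, we have $u(j)+u(\sigma j)\le N+1$ for all $j$. Summing over a period forces equality. So $u$ commutes with $\sigma$, and hence with the reflection in every mirror.

The codimension of $\mathfrak s(\Lambda)\cap\mathfrak s(\tilde\Lambda)$ in $\mathfrak s(\Lambda)$ is the number of coordinates $(j,l)$ with $j+l\le N+1<u(j)+u(l)$. Writing $l=\sigma j'$, this condition says that $(j,j')$ is an inversion of $u$.

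The symmetry $(j,l)\sim(l,j)$ acts on inversions by $(j,j')\mapsto(\sigma j',\sigma j)$. An inversion is fixed modulo translation exactly when its midpoint is a mirror. It then gives a coordinate exactly when that mirror is orthogonal. Let $\nu_+$ and $\nu_-$ count the fixed inversions with orthogonal and symplectic midpoint, respectively. The codimension is then

$$\frac{\ell-\nu_+-\nu_-}2+\nu_+=\frac{\ell+\nu_+-\nu_-}2.$$

For a mirror $\xi$ and $j<\xi$, the pair $(j,2\xi-j)$ is an inversion exactly when $u(j)>\xi$. So $\nu_+$ and $\nu_-$ count the pairs consisting of an arc and a mirror of the corresponding kind strictly inside it.

No endpoint of an arc is a mirror, because $u$ fixes integral mirrors. Every arc starts at a zero of $\gamma$ and ends at a one. By the definition of $\gamma$, it therefore contains exactly one more orthogonal mirror than symplectic mirrors. Hence $\nu_+-\nu_-=\mathsf a$.

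Thus the codimension equals the orbit dimension (7). It is constant along the orbit, and by the choice of $C$ it is unaffected by truncation. This proves (6), and hence (5).

Lemma 2.2 and (4) now give Proposition 5.1. ∎

## 6. Proof of the Theorem

### 6.1 Equations for $\mathfrak a$

A *self-orthogonal flag* is a complete flag $V=V^0\supset\dots\supset V^N=0$ with $(V^i)^\perp=V^{N-i}$. Given one that is $B$-stable, put

$$\Omega=\{(i,j)\in\{0,\dots,N\}^2:\ (xV^i,V^j)=0\text{ for all }x\in\mathfrak a\}.$$

This set is symmetric and closed under increasing either index. It contains all pairs with $i+j\ge N-1$. In type $D$ it also contains $(n-1,n-1)$, because the form $(x\,\cdot,\cdot)$ is alternating.

**Lemma 6.1.** *The $B$-stable flag can be chosen so that*

$$\mathfrak a=\{x\in\mathfrak g:\ (xV^i,V^j)=0\text{ for all }(i,j)\in\Omega\}.$$

*Proof.* Choose weight vectors $v_i\in V^{i-1}\setminus V^i$. The root coordinates on $\mathfrak n$ are the numbers $(xv_i,v_j)$ with $i+j\le N$ and $i\le j$. In the orthogonal case we require $i<j$. View $\Psi$ as a set of such pairs.

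Lowering one index by one, within the set of root pairs, adds a simple root. The only exception is the step from $n+1$ to $n$ in type $D$.

In that type, the sets $\{i:(i,n)\in\Psi\}$ and $\{i:(i,n+1)\in\Psi\}$ are initial segments of $\{1,\dots,n-1\}$. Exchanging $v_n$ and $v_{n+1}$ gives the other $B$-stable self-orthogonal flag. So we may assume that the first set contains the second.

Now $\Psi$ is closed under lowering indices. Hence, whenever the coordinate $(xv_i,v_j)$ of $\mathfrak g$ is not in $\Psi$, we have $(i-1,j-1)\in\Omega$. ∎

Let $\hat X$ be the variety of pairs $(V^\bullet,x)$, with $V^\bullet$ self-orthogonal and $x\in\mathfrak g$ satisfying these equations. Then $X_{\mathfrak a}$ is a connected component of $\hat X$. Put

$$k(j)=\min\{i:(i,N-j)\in\Omega\}\quad(1\le j\le N),\qquad m=N-\min\{i:(i,i)\in\Omega\}.$$

The function $k$ is weakly increasing, and $k(j)<j$. Moreover $k(m)\le N-m\le m$. In type $D$ we have $m\ge n+1$.

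### 6.2 The word

For $0\le a\le b\le N$, let $\mathbf w[a,b]$ be a reduced word for the longest element of the finite group $\langle s_{b+1},\dots,s_{a+M-1}\rangle$. Galleries of this type starting at a given flag end at exactly those flags that agree with it in positions $a,\dots,b$. Put

$$\mathbf i=\mathbf w[k(1),0]\ \mathbf w[k(2),1]\cdots\mathbf w[k(m),m-1]\ \mathbf w[N-m,m].$$

Let $\Gamma_0=O^M$. For $1\le j\le m$, let $\Gamma_j$ be the lattice in position $j$ after the $j$-th block. By induction, the flag at that stage contains $\Gamma_{k(j)},\dots,\Gamma_j$. The chains that arise are exactly the chains of lattices $\Gamma_j$ of index $j$ with

$$\Gamma_{j-1}\supset\Gamma_j\supset t\Gamma_{k(j)}\qquad(1\le j\le m).\tag{8}$$

The last flag can be any periodic flag containing $\Gamma_{N-m},\dots,\Gamma_m$.

On $S_{\mathbf i}$ the last flag is self-dual. Setting $\Gamma_j=\Gamma_{N-j}^\vee$ for $m<j\le N$ gives a self-dual chain $\Gamma_0\supset\dots\supset\Gamma_N$. The space $\Gamma_0/\Gamma_N$ then carries a nondegenerate $\varepsilon$-symmetric form, a self-orthogonal flag, and the skew endomorphism $t$.

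These data satisfy the equations of $\hat X$. Indeed, let $(i,j)\in\Omega$ with $i\le j<N$. Then $(j,j)\in\Omega$, so $N-j\le m$. Also $k(N-j)\le i$. Hence (8) gives $t\Gamma_i\subset\Gamma_{N-j}=\Gamma_j^\vee$.

### 6.3 Comparison with $X_{\mathfrak a}$

Let $\mathcal N\subset\mathfrak g$ be the nilpotent cone. Let $\mathcal P$ be the variety of triples $(x,\psi,\beta)$ such that:

- $x\in\mathcal N$;
- $\psi:O^M\to V$ is a surjection of $O$-modules, where $t$ acts on $V$ by $x$;
- $\beta\in\mathcal H$, and $\beta(v,v')=(\psi v,\psi v')$ for all $v,v'\in O^M$.

The map $\psi$ is determined by $x$ and $\psi|_{\mathbb C^M}$. The last condition prescribes exactly the polar part of $h$. So $\mathcal P$ is open in the product of $\mathcal N$ with an affine space, and $\mathcal P\to\mathcal N$ is smooth.

Its image contains $0$. To see this, take $h=t^{-1}J\oplus J'$, where $J$ is a Gram matrix of $V$ and $J'$ is an invertible $(-\varepsilon)$-symmetric $2\times2$ matrix.

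At a point of $\mathcal P$, the lattice $\ker\psi=\Gamma_0\cap\Gamma_0^\vee$ has index $N$. Admissibility shows that $\Gamma_0^\vee$ has index at least $N$. Hence $\ker\psi=\Gamma_0^\vee$.

Each nonempty fibre of $\mathcal P\to\mathcal H$ is therefore the set of isometries $\Gamma_0/\Gamma_0^\vee\to V$, and has dimension $\dim G$. It follows that

$$\hat T=(S_{\mathbf i}\times_{\mathcal H}\mathcal P)_{\rm red}$$

is the bundle over $S_{\mathbf i}$ of isometries $\Gamma_0/\Gamma_N\to V$. This is a principal bundle for the isometry group of $V$. So $\hat T\to S_{\mathbf i}$ is smooth with trivial relative canonical bundle.

By §6.2, the rule $V^j=\psi(\Gamma_j)$ defines a projective morphism $\hat T\to\hat X\times_{\mathcal N}\mathcal P$.

**Lemma 6.2.** *This morphism is surjective.*

*Proof.* Given $(V^\bullet,x,\psi,\beta)$, put $\Gamma_j=\psi^{-1}(V^j)$. This chain is self-dual and satisfies (8). In particular $t\Gamma_{N-m}\subset\Gamma_m$.

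The pairing $\beta(t^{-1}v,v')$ is nondegenerate and $(-\varepsilon)$-symmetric on $\Gamma_m/t\Gamma_{N-m}$. A self-orthogonal flag in this space extends $\Gamma_{N-m},\dots,\Gamma_m$ to a self-dual periodic flag. By §6.2, some gallery has this last flag and the given chain. ∎

Let $T\subset\hat T$ be the preimage of $X_{\mathfrak a}\times_{\mathcal N}\mathcal P$. It is open and closed in $\hat T$. For a subword $\mathbf j$ of $\mathbf i$, let $T_{\mathbf j}\subset T$ be the preimage of $S_{\mathbf j}$.

### 6.4 Conclusion

Since $\mu$ is dominant, $\mathcal L_\mu$ is pulled back from an ample line bundle on a partial flag variety $Q$ of $G$, possibly a point. A point of $Q$ records some of the subspaces $V^1,\dots,V^n$. In type $D$ it may also record the second Lagrangian between $V^{n+1}$ and $V^{n-1}$.

The preimages of these subspaces under $\psi$ are among the lattices $\Gamma_j$ and the twin of the last flag. For the twin we use $m\ge n+1$, which ensures that the last flag contains $\Gamma_{n-1},\Gamma_n,\Gamma_{n+1}$. These lattices define a recording map $f:S_{\mathbf j}\to Y\times\mathcal H$ for every subword $\mathbf j$.

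By Proposition 5.1, $Rf_*\mathcal G_{\mathbf j}\in{}^pD^{\le0}$. Pull back along $\mathcal P\to\mathcal H$ and shift by $\dim G$. Proper base change shows that the corresponding complex on $T_{\mathbf j}$ has direct image in ${}^pD^{\le0}(Y\times\mathcal P)$.

The map $T_{\mathbf j}\to Y\times\mathcal P$ factors through the map $Q\times\mathcal P\to Y\times\mathcal P$ given by taking preimages under $\psi$. The latter is proper and injective. So the same estimate holds on $Q\times\mathcal P$, and Lemma 2.1 gives

$$R^i(T_{\mathbf j}\to\mathcal P)_*\big(\omega_{T_{\mathbf j}}(D_*)\otimes\mathcal L_\mu\big)=0\qquad(i>0).$$

The filtration of Proposition 4.1 pulls back to a filtration of $\mathcal O_T$ with quotients $\omega_{T_{\mathbf j}}(D_*)$. Therefore

$$R^i(T\to\mathcal P)_*\mathcal L_\mu=0\qquad(i>0).\tag{9}$$

By Lemma 6.2, $\tau:T\to X_{\mathfrak a}\times_{\mathcal N}\mathcal P$ is a projective surjection onto a smooth irreducible variety. So $\mathcal O\to R\tau_*\mathcal O_T$ splits. Indeed, resolve a closed subvariety of $T$ that is surjective and generically finite over the target. Its trace map, divided by its degree, gives a splitting.

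Thus (9) also holds with $X_{\mathfrak a}\times_{\mathcal N}\mathcal P$ in place of $T$.

Let $\pi:X_{\mathfrak a}\to\mathcal N$ be the projection, and let $i>0$. By flat base change, the coherent sheaf $R^i\pi_*\mathcal L_\mu$ vanishes on the image of $\mathcal P$, which contains $0$. Its support is closed and stable under scaling, so the support is empty. Since $\mathcal N$ is affine, $H^i(X_{\mathfrak a},\mathcal L_\mu)=0$. ∎
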